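# Positive sectional curvature on all the cohomogeneity one manifolds $P_k$ and $Q_k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that each of the seven-manifolds $P_k$, $Q_k$ of Grove, Wilking and Ziller carries an invariant metric of positive sectional curvature. This completes the classification of closed simply connected positively curved manifolds of cohomogeneity one.

## 1. Introduction

Podestà and Verdiani [PV] reduced the study of positively curved seven-manifolds of cohomogeneity one to actions of $S^3\times S^3$. In even dimensions, Verdiani [V] showed that only rank one symmetric spaces occur. In odd dimensions, Grove, Wilking and Ziller [GWZ, Theorem A] showed that a closed simply connected example is one of the following:

- a sphere with a linear action;
- one of the positively curved spaces $E^7_p$, $B^{13}_p$, $B^7$;
- one of the seven-dimensional candidates $P_k$, $Q_k$ ($k\ge1$) or $R$.

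Verdiani and Ziller [VZ] excluded $R$. All the $P_k$ and $Q_k$ have invariant metrics of nonnegative curvature [GZ]. Invariant metrics of positive curvature were known on three of them: $P_1=S^7$, the Aloff–Wallach space $Q_1$, and $P_2$. The last case is due to Grove–Verdiani–Ziller [GVZ] and Dearricott [D]. It is conjectured in [GVZ] that all $P_k$ and $Q_k$ admit such metrics. To my knowledge, the recent constructions on exotic spheres and products of spheres, such as [HLY, Ga, GFL], settle no further case.

**Theorem.** *For every $k\ge1$, both $P_k$ and $Q_k$ admit a smooth $S^3\times S^3$-invariant metric of positive sectional curvature.*

We prove the new cases: $P_k$ for $k\ge3$ and $Q_k$ for $k\ge2$.

**Corollary 1.** *A closed simply connected cohomogeneity one manifold has an invariant metric of positive curvature if and only if it is equivariantly diffeomorphic to a rank one symmetric space with a linear action, or to one of $E_p^7$, $B_p^{13}$, $B^7$, $P_k$, $Q_k$ with an action listed in [GWZ].*

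The manifold $P_k$ is 2-connected with $\pi_3(P_k)=\mathbb Z_k$ [GWZ, Theorem C]. Hence:

**Corollary 2.** *There are infinitely many homotopy types of closed 2-connected seven-manifolds of positive curvature.*

As noted in [GWZ, GVZ], this contradicts a finiteness conjecture of Fang and Rong.

**Method.** Our curvature formula resembles the identity in [PV, Lemma 3.1]: for a suitable Killing field of length $f$, the radial curvature is $-f''/f$. It is used there as an obstruction, as is its matrix version in [VZ]. For the inverse metric $h=f^{-2}$ it reads
$$h''/2h=\sec+3(f'/f)^2 .$$
Our formula holds for all planes, and we use it for existence. The analogue of the left side is a polynomial in the inverse metric, and its positivity gives positive curvature after a Cheeger deformation [C].

Near one singular orbit we obtain positivity by imitating a convex hypersurface in the noncompact symmetric space $G_2/SO(4)$. Near the other, the problem reduces to an inequality on a surface, which we solve explicitly.

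Lemma 1 rests on Müter's curvature formula [M]; see [CSS] for a related criterion. The cubic terms in Lemma 2 occur in [HT], and the splitting (9) is a form of Thorpe's trick [T].

## 2. A criterion for positive curvature

Let a Lie algebra $\mathfrak g$ act by Killing fields on a Riemannian manifold. For tangent vectors $X,Y$ at a point, put
$$\mathcal S(X,Y)=\langle R(X,Y)Y,X\rangle+3\sup_{U\in\mathfrak g}\big(2\langle\nabla_XU,Y\rangle-|U|^2\big)\in(-\infty,\infty].\tag{1}$$
This is lower semicontinuous in all the data. Where the action is locally free, the supremum is $\sum_i\langle\nabla_XU_i,Y\rangle^2$, for a basis $U_i$ that is orthonormal at the point.

Now let $\mathfrak g$ be the Lie algebra of a compact group $G$ acting isometrically. Identify $\mathfrak g^*$ with $\mathfrak g$ by a bi-invariant inner product $\langle\,,\rangle_0$, with dual form $h_0$. The *moment* of $X$ is the covector $U\mapsto\langle X,U\rangle$. Call a plane *commuting* if the moments of its vectors commute.

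The Cheeger deformation with parameter $\lambda$ is the quotient metric on $(M\times G)/G$, where $G$ has the metric $\lambda^{-1}\langle\,,\rangle_0$. It adds $\lambda h_0$ to the inverse metric.

**Lemma 1.** *If $\mathcal S>0$ on all commuting planes over a compact set, then for large $\lambda$ the Cheeger deformation has positive curvature there.*

*Proof.* Let $X,Y$ be orthonormal, with moments $\xi,\eta$. The corresponding horizontal vectors in $M\times G$ are $(X,-\lambda\xi)$ and $(Y,-\lambda\eta)$. By O'Neill's formula, the unnormalized curvature of their image is
$$\langle R(X,Y)Y,X\rangle+\frac{\lambda^3}4|[\xi,\eta]|_0^2+3\sup_U\Big(2\langle\nabla_XU,Y\rangle\pm\lambda\langle[\xi,\eta],U\rangle_0-|U|^2-\frac{|U|_0^2}\lambda\Big).$$
Suppose this is nonpositive along a convergent sequence of planes with $\lambda\to\infty$. Then $[\xi,\eta]=O(\lambda^{-3/2})$, so the limit plane is commuting. Passing to the limit for each fixed $U$ gives $\mathcal S\le0$ on that plane, a contradiction. ∎

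Consider a metric $dt^2+h(t)^{-1}$ on an interval times a Lie group, where $h(t)\in S^2\mathfrak g$ is left invariant. For a symmetric form $B$ and a given pair of arguments $\xi,\eta$, write
$$\det B=B(\xi,\xi)B(\eta,\eta)-B(\xi,\eta)^2.$$
Every plane has a basis $x+\tau\partial_t,\ y$, with $x=h\xi$ and $y=h\eta$. Put $\mathsf a=[x,\eta]$, $\mathsf b=[\xi,y]$ and $\mathsf c=[x,y]$. Brackets of vectors with covectors denote the coadjoint action.

**Lemma 2.** *On this basis $\mathcal S$ equals*
$$\begin{aligned}\mathcal Q={}&\tfrac12\tau^2h''(\eta,\eta)-\tau\big(h'(2\mathsf a+\mathsf b,\eta)-h'(\xi,[y,\eta])\big)-\tfrac14\det h'\\&-(\mathsf a+\mathsf b)(\mathsf c)+h(\mathsf a,\mathsf a)+h(\mathsf a,\mathsf b)+h(\mathsf b,\mathsf b)-h([x,\xi],[y,\eta]).\end{aligned}$$
*If the group is compact and $[\xi,\eta]=0$, then $\mathcal Q$ is unchanged by $h\mapsto h+\lambda h_0$.*

*Proof.* Put $\mathsf d=\mathsf c-h(\mathsf a+\mathsf b)$. On an orbit, Koszul's formula gives $\nabla_xy=\frac12\mathsf c+\frac12h(\mathsf a-\mathsf b)$. The intrinsic curvature of $x,y$ is
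$$\tfrac12(\mathsf a+\mathsf b)(\mathsf c)-\tfrac34|\mathsf c|^2+\tfrac14h(\mathsf a-\mathsf b,\mathsf a-\mathsf b)-h([x,\xi],[y,\eta]).$$
This is the second line of $\mathcal Q$ minus $\frac34|\mathsf d|^2$. The Gauss equation adds $-\frac14\det h'$. The Codazzi and radial equations give
$$2\langle R(x,y)y,\partial_t\rangle=-\tfrac32\langle\mathsf d,h'\eta\rangle-h'(2\mathsf a+\mathsf b,\eta)+h'(\xi,[y,\eta]),$$
$$\langle R(\partial_t,y)y,\partial_t\rangle=\tfrac12h''(\eta,\eta)-\tfrac34|h'\eta|^2 .$$
So the curvature of the plane is $\mathcal Q-\frac34|\mathsf d+\tau h'\eta|^2$. For an action field $U$, Koszul's formula gives $\langle\nabla_{x+\tau\partial_t}U,y\rangle=-\frac12\langle U,\mathsf d+\tau h'\eta\rangle$. Hence $\mathcal S=\mathcal Q$.

If $[\xi,\eta]=0$, adding $\lambda h_0$ preserves $\mathsf a,\mathsf b,[x,\xi],[y,\eta]$ and adds $\lambda(\mathsf a+\mathsf b)$ to $\mathsf c$. Thus $\mathcal Q$ changes by
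$$-\lambda\big(\langle\mathsf a,\mathsf b\rangle_0+\langle[x,\xi],[y,\eta]\rangle_0\big),$$
which vanishes by the Jacobi identity. ∎

The expression $\mathcal Q$ is polynomial in the structure constants and in $h,h',h'',\xi,\eta,\tau$. In particular it makes sense for indefinite $h$.

On a cohomogeneity one manifold with finite principal isotropy, call a smooth invariant tensor $\partial_t^2+h(t)$ **good** if:

- $\mathcal Q>0$ at regular points whenever $\xi+\tau\,dt$ and $\eta$ are independent and $[\xi,\eta]=0$;
- along the singular orbits the tensor is positive definite, and $\mathcal S>0$ on commuting planes.

**Lemma 3.** *A closed manifold with a good tensor has an invariant metric of positive curvature.*

*Proof.* Take the inverse metric $\partial_t^2+h+\lambda h_0$ with $\lambda$ large. Near the singular orbits, apply Lemma 1 to $h$. On the remaining compact set, $h+\lambda_0h_0$ is positive definite for some $\lambda_0$. It is good by Lemma 2, so Lemma 1 applies to it. ∎

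## 3. The manifolds

Let $G=S^3\times S^3$. We use the group diagrams of [GVZ, §1], conjugated by $(1,i)$. In both families $K^-=\{(e^{i\theta},e^{i\theta})\}H$. The other groups are
$$\begin{array}{lll}P_k:&H=\langle(i,i),(j,-j)\rangle,&K^+=\{(e^{j(2k+1)\theta},e^{j(2k-1)\theta})\}H,\\Q_k:&H=\{(\pm1,\pm1),(\pm i,\pm i)\},&K^+=\{(e^{j(k+1)\theta},e^{jk\theta})\}H.\end{array}$$

Let $\iota_1=i/2$, $\iota_2=j/2$ and $\iota_3=[\iota_2,\iota_1]$. For real $p>q>0$, put $d=p-q$ and define a basis of $\mathfrak g$:
$$\begin{array}{lll}e_0=(1,1)\iota_1,&e_1=(p,q)\iota_3,&V=(p,q)\iota_2,\\e_2=d(-p,q)\iota_1,&e_3=pqd(-1,1)\iota_3,&Z=pqd(-1,1)\iota_2.\end{array}$$
The nonzero brackets are
$$\begin{array}{llll}[V,e_0]=e_1,&[V,e_1]=e_2-pq\,e_0,&[V,e_2]=e_3-d^2e_1,&[V,e_3]=-pq\,e_2,\\ [Z,e_0]=e_3,&[Z,e_1]=-pq\,e_2,&[Z,e_2]=pqd^2e_1,&[Z,e_3]=-(pqd)^2e_0,\\ [e_0,e_1]=V,&[e_0,e_3]=Z,&[e_2,e_1]=Z-d^2V,&[e_2,e_3]=pqd^2V.\end{array}\tag{2}$$

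Put $n=k-\frac12$ for $P_k$ and $n=k$ for $Q_k$. The new cases are those with $n\ge2$. We take
$$p=\sqrt{(n+1)/n},\qquad q=1/p,\qquad b=d^2=\frac1{n(n+1)}\le\frac16 .$$

The circle $K_0^-$ meets $H$ in 4 points. The circle $K^+_0$ meets $H$ in 4 points for $P_k$ and in 2 points for $Q_k$. Hence $e_0$ rotates the left normal disc with speed $2$, and $V$ rotates the right normal disc with speed $d$. All our tensors $h$ are block diagonal for $\mathfrak g=\bigoplus_m\mathbb R^2\iota_m$, so they are $H$-invariant.

At either singular orbit, let $\mathfrak m$ be the span of the five basis vectors other than the circle generator. The normal disc $\Sigma$ will be orthogonal to $\mathfrak m$. A smooth metric is then specified by a smooth rotationally symmetric metric on $\Sigma$ and a smooth equivariant map from $\Sigma$ to the inner products on $\mathfrak m$.

We will use the following observation.

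$(*)$ *In the chart $(y,z)\mapsto\exp(y)z$, with $y\in\mathfrak m$ small and $z\in\Sigma$, the metric and the action fields depend smoothly on these data and on the structure constants.*

This holds for arbitrary Lie algebras, so it applies when $\mathfrak g$ degenerates.

## 4. The left end

Let $\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition of the split real form of $\mathfrak g_2$. Use one multiple of the Killing form, with the appropriate signs, as inner product on both summands. Normalize it so that, in orthonormal coordinates on a maximal abelian subspace $\mathfrak a\subset\mathfrak p$, the simple roots are
$$\alpha_1=\sqrt3\,x_1,\qquad\alpha_2=\tfrac12(x_2-\sqrt3\,x_1).$$
The algebra $\mathfrak k\cong\mathfrak{so}(3)\oplus\mathfrak{so}(3)$ is the orthogonal sum of lines $\mathfrak k_\alpha$, one for each positive root. We claim that these lines are spanned by the basis of §3 for $(p,q)=(3,1)$, with the following roots and squared norms.

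| $x$ | $e_0$ | $V$ | $e_1$ | $e_2$ | $e_3$ | $Z$ |
|---|---|---|---|---|---|---|
| $\alpha_x$ | $\alpha_1$ | $\alpha_2$ | $\alpha_1+\alpha_2$ | $\alpha_1+2\alpha_2$ | $\alpha_1+3\alpha_2$ | $2\alpha_1+3\alpha_2$ |
| $N_x$ | $4/3$ | $4$ | $4$ | $16$ | $48$ | $48$ |

To see this, let $k_i\in\mathfrak k_{\alpha_i}$ be the difference of the two Chevalley generators, so that $|k_i|=2/|\alpha_i|$. The root strings show that $\operatorname{ad}k_1$ has rotation speeds $1,1$, that $\operatorname{ad}k_2$ has speeds $3,1$, and that $(\operatorname{ad}k_1)^2k_2=-k_2$. So we may identify $k_1=e_0$ and $k_2=V$.

Their norms force $|(\iota_m,0)|^2=\frac13$ and $|(0,\iota_m)|^2=1$. The basis is then orthogonal, with the stated norms. Orthogonalizing the vectors $(\operatorname{ad}V)^je_0$ identifies the lines $\mathfrak k_{\alpha_1+j\alpha_2}$, and $Z$ spans the remaining line. This proves the claim.

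Inspection of (2) shows:

$(**)$ *If $z$ occurs in $[x,y]$, then $\alpha_x+\alpha_y-\alpha_z=m_1\alpha_1+m_2\alpha_2$ with $m_1,m_2\ge0$. Its coefficient is a homogeneous polynomial of degree $m_2$ in $(p,q)$.*

Fix $\varphi\in(0,\pi/6)$. Choose a smooth odd function $\theta$ with $\theta'>0$ on $[0,1)$ and $\theta=\pi/6-\varphi$ on $[1,\infty)$. Define a curve in $\mathfrak a$ by
$$c(0)=(0,2\Lambda),\qquad c'=(\cos\theta,-\sin\theta).$$
From now on, roots are evaluated at $c(t)$. With the $(p,q)$ of our manifold, put
$$h^-=\frac{e_0^2}{N_{e_0}\sinh^2\alpha_1}+\sum_{x\ne e_0}\frac{4e^{-2\alpha_x}}{N_x}\,x^2.\tag{3}$$

This defines a smooth metric at $t=0$. Indeed, the length of $e_0$ extends to an odd function with derivative 2, and the coefficient of $e_2^2$ is even. The planes $\langle V,e_1\rangle$ and $\langle Z,e_3\rangle$ rotate at half the speed of the disc. On each of them the sum of the two coefficients is even and their difference is odd, as smoothness requires.

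**Proposition 4.** *There is $F_0$ such that, for all large $\Lambda$, the tensor (3) is good on $\{t\ge0:e^{\alpha_2}\ge F_0\}$.*

*Proof.* First consider the hypersurface of $G_2/SO(4)$ swept out by the $SO(4)$-orbits of $\exp c(t)$, for $\alpha_2>0$. Its inverse metric on the orbits is $\sum_x x^2/(N_x\sinh^2\alpha_x)$, with $(p,q)=(3,1)$. For the normal $\mathbf n=(\sin\theta,\cos\theta)$, its principal curvatures are $\theta'$ and the numbers $\alpha(\mathbf n)\coth\alpha$.

Translate a point of the curve to the origin, and let $X,Y\in\mathfrak p$ be orthonormal tangent vectors. Their ambient curvature is $-|[X,Y]|^2$. After translation, the Killing field of $U=\sum U_\alpha\in\mathfrak k$ has $\mathfrak k$-part $\sum\cosh\alpha\,U_\alpha$ and squared length $\sum\sinh^2\alpha\,|U_\alpha|^2$.

Choose $U$ so that this $\mathfrak k$-part is $\pm[X,Y]$. With the appropriate sign, $\langle\nabla_XU,Y\rangle=|[X,Y]|^2$, and the field has length at most $|[X,Y]|$. Inserting this $U$ in (1) and using the Gauss equation gives
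$$\mathcal S\ge2|[X,Y]|^2+\det\mathrm{II}.$$

The right side has a positive lower bound independent of $t$ and $\Lambda$. For small $t$, all principal curvatures are uniformly positive. For the other $t$, the angle $\theta$ lies in a compact subinterval of $(0,\pi/6)$. The principal curvatures along the orbits are then uniformly positive, and all $|\alpha(c')|$ are bounded below. So $\det\mathrm{II}$ controls the planes not close to containing $c'$, and $|[X,Y]|$ controls the others.

It remains to compare (3) with this hypersurface.

For $t\ge1$, use the orthonormal frames proportional to the two bases. By $(**)$, their structure constants are bounded and differ by $O(e^{-\alpha_2})$. The same holds for $h'$ and $h''$ in these frames. Lemma 2 gives $\mathcal Q>0$ once $e^{\alpha_2}\ge F_0$, for a suitable $F_0$.

For $t\le1$, multiply each basis vector $x$ by $e^{-m\Lambda}$, where $m$ is the coefficient of $\alpha_2$ in $\alpha_x$. This replaces $(p,q)$ by $e^{-\Lambda}(p,q)$ in (2). By $(*)$, both metrics and their action fields converge smoothly to the same limit as $\Lambda\to\infty$. The element $U$ above has bounded coefficients in the new basis, since $|U_\alpha|\le|[X,Y]|/\cosh\alpha$. Using the same coefficients in (1) gives $\mathcal S>0$ for (3) when $\Lambda$ is large. ∎

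## 5. The right end: reduction to a surface

Let $s$ be the distance from the right singular orbit, and let $E=\langle e_0,\dots,e_3\rangle$. We use
$$h^+=F(s)^{-2}V^2+\varepsilon\,\Phi(s)+\varepsilon^2\mu(s)Z^2,\qquad\Phi(s)\in S^2E,\tag{4}$$
where $\Phi$ has no terms $e_ie_j$ with $i-j$ odd.

Write elements of $E^*$ as $(u,v)$, where $u=(u_1,u_3)$ and $v=(v_1,v_3)$ belong to the two factors of $G$. As linear functions on $E^*$,
$$e_0=u_1+v_1,\quad e_1=pu_3+qv_3,\quad e_2=d(qv_1-pu_1),\quad e_3=d(v_3-u_3).\tag{5}$$
Let $D$ be the transpose of $\operatorname{ad}V$. It rotates $u$ and $v$ with speeds $p$ and $q$. It differentiates $e_0,e_1,e_2,e_3$ to $e_1,\ e_2-e_0,\ e_3-be_1,\ -e_2$.

Call $f,g\in E^*$ *commuting* if their $u$-components are linearly dependent and so are their $v$-components.

Give the disc $\Sigma$ the metric $ds^2+F^2d\phi^2$, with $\phi$ taken modulo $2\pi/d$. Let $K$ be its curvature. Extend $\Phi$ to $\Sigma$ by $\Phi(s,\phi)(f,g)=\Phi(s)(e^{\phi D}f,e^{\phi D}g)$.

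For $(X,f),(Y,g)\in T\Sigma\oplus E^*$, let $\mathrm{vol}$ be the oriented area of $X,Y$, and define
$$O=\Phi(f,Dg)-\Phi(Df,g),$$
$$\mathcal H=\nabla^2_{XX}\Phi(g,g)-2\nabla^2_{XY}\Phi(f,g)+\nabla^2_{YY}\Phi(f,f),$$
$$\mathcal P=K\,\mathrm{vol}^2+\frac3{F^2}\Big(F'\,\mathrm{vol}+\frac O2\Big)^2+\frac12\mathcal H-\frac14\sum_{i=1}^2\det(\partial_i\Phi).\tag{6}$$
Here $\partial_1,\partial_2$ is an orthonormal frame, and determinants are taken on $f,g$. At the origin, the second term of (6) means $0$ if $F'\mathrm{vol}+O/2=0$, and $+\infty$ otherwise. A change of basis of the plane multiplies $\mathcal P$ by the square of its determinant.

Call $(F,\Phi)$ **admissible** if:

- the metric and $\Phi$ are smooth on $\Sigma$, $F'>0$, and $\Phi(0)$ is positive definite;
- $\mathcal P>0$ for all independent $(X,f),(Y,g)$ with $f,g$ commuting.

The second condition is unaffected by multiplying $\Phi$ by a positive constant, by rescaling $s$ and $F$ by the same factor, or by adding a constant form $c_1|u|^2+c_2|v|^2$ to $\Phi$.

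**Proposition 5.** *Let $(F,\Phi)$ be admissible on $[0,s_1]$. Let $\mu$ be smooth, even and positive, with $\mu''>0$. Then (4) is good for small $\varepsilon>0$. This remains true if $\Phi$ is changed, outside a fixed neighborhood of $0$, by a term that tends to zero in $C^2$ with $\varepsilon$.*

*Proof.* Use the basis $V,\sqrt\varepsilon\,e_j,\varepsilon Z$, in which the coefficients of (4) do not depend on $\varepsilon$. By (2), the Lie algebra converges to $\mathbb RV\ltimes\mathfrak n$. Here $\mathfrak n=E\oplus\mathbb RZ$, with $Z$ central and $[E,E]\subset\mathbb RZ$.

Suppose there are commuting planes violating goodness for a sequence $\varepsilon\to0$. Pass to a limit plane, spanned by $(X,f,z_1)$ and $(Y,g,z_2)$ in $T\Sigma\oplus E^*\oplus\mathbb R$. If its base point has $s>0$, then $\mathcal Q\le0$ on it by continuity. If $s=0$, then $\mathcal S\le0$ by $(*)$ and semicontinuity.

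The $\iota_2$-component of the commutation relation says that $f,g$ commute. The leading term of its $E$-component, of order $\varepsilon^{-3/2}$, gives $z_1g=z_2f$. Here we use that a nonzero element of $\mathbb R^2\iota_2$ orthogonal to $V$ acts invertibly on $E$. After a change of basis there are two cases:

1. $z_1=z_2=0$;
2. $z_1=0$, $f=0$ and $z_2\ne0$.

We claim that the limit value is $\mathcal P$ in case 1, and $\mathcal P+\frac12z_2^2\nabla^2\mu(X,X)$ in case 2. Both are positive: in case 2 we have $\mathcal P\ge0$, $X\neq0$ and $\nabla^2\mu>0$. So the claim gives a contradiction.

By polynomiality it suffices to prove the claim where $\Phi>0$. The limit metric is then the orthogonal sum of the metric of $\Sigma$ and a family of left-invariant metrics on the group of $\mathfrak n$.

In case 1 the plane is horizontal for the quotient by $Z$, and the contribution of $Z$ to (1) is exactly O'Neill's term. So we may compute on $\Sigma\times E$ with fiber metric $\Phi^{-1}$.

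Put $x=\Phi f$, $y=\Phi g$ and $\mathsf w=(\partial_X\Phi)g-(\partial_Y\Phi)f$. A translation field $U$ satisfies $\nabla_XU=-\frac12(\partial_X\Phi)\Phi^{-1}U$. The Gauss equation and the Killing identity $\nabla^2_{X,Y}U=R(X,U)Y$ give the curvature of $X+x,\ Y+y$ as
$$K\,\mathrm{vol}^2+\tfrac12\mathcal H-\tfrac14\textstyle\sum_i\det(\partial_i\Phi)-\tfrac34|\mathsf w|^2.$$
Since $\langle\nabla_{X+x}U,Y+y\rangle=-\frac12\langle U,\mathsf w\rangle$, the translations contribute $\frac34|\mathsf w|^2$ to (1). The field $V$ is $\partial_\phi$ plus the linear field $\operatorname{ad}V$ on $E$. Hence $|V|=F$ and
$$\langle\nabla_{X+x}V,Y+y\rangle=F'\mathrm{vol}+O/2.$$
The total is (6).

In case 2 the first vector is tangent to the totally geodesic surface $\Sigma$. The terms that occur are determined by the Killing fields along $\Sigma$ and do not involve the bracket of $\mathfrak n$. So the same calculation applies, with $\Phi+\mu Z^2$ in place of $\Phi$. ∎

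## 6. An admissible pair

**Proposition 6.** *Let $0<b\le1/6$. For all small $\varphi>0$ there is an admissible pair on $[0,\infty)$ such that, for large $s$,*
$$F=\mathrm{const}\cdot e^{s\cos\varphi},\qquad\Phi=e^{\gamma s}\Big(e_0^2+\frac{e_1^2}{3F^2}+\frac{e_2^2}{12F^4}+\frac{e_3^2}{36F^6}\Big),\tag{7}$$
*where $\gamma=3\cos\varphi+\sqrt3\sin\varphi$.*

We give an explicit solution outside a disc, then fill in the disc, and finally adjust the solution near infinity.

Write $X=\tau_1\partial_s+\omega_1\partial_\phi$ and $Y=\tau_2\partial_s+\omega_2\partial_\phi$. Put
$$\Delta=\tau_1\omega_2-\tau_2\omega_1,\qquad\mathbf t=\tau_1g-\tau_2f,\qquad\mathbf o=\omega_1g-\omega_2f.$$
Then
$$\mathcal H=\Phi_{ss}(\mathbf t,\mathbf t)+2\Big(\Phi_{s\phi}-\frac{F'}F\Phi_\phi\Big)(\mathbf t,\mathbf o)+(\Phi_{\phi\phi}+FF'\Phi_s)(\mathbf o,\mathbf o).\tag{8}$$
Also $\mathbf t\wedge\mathbf o=\Delta\,f\wedge g$. So for any alternating form $\Gamma$ on $E^*$, with $z=2FF'\Delta$,
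$$\mathcal P=\tfrac12\big(\mathcal H+2\Gamma(\mathbf t,\mathbf o)\big)+\frac{\mathcal C}{4F^2},\tag{9}$$
where
$$\mathcal C=3(z+O)^2-\frac{FF''}{F'^2}z^2-\frac{2F}{F'}z\,\Gamma(f,g)+\mathcal R,\qquad\mathcal R=-\det\Phi_\phi-F^2\det\Phi_s .$$

### 6.1. The explicit solution

By (5), we have the identities
$$I:=b(e_0^2+e_1^2)+e_2^2+e_3^2=b(1+p^2)|u|^2+b(1+q^2)|v|^2,$$
$$\Psi:=(1-\tfrac b4)e_0^2-e_0e_2+e_1^2-\tfrac14e_3^2=(1+\tfrac b4)|pu+qv|^2-\tfrac14I.$$
Let $r$ be a translate of $s$, and put $\zeta=\frac32e^{-2r}$. On the half-line $r\ge r_0$ where $\zeta\le1$, define
$$F=\frac4{\sqrt{27}}\sinh r,\qquad\Phi=\sinh r\Big(\Psi+\frac{1-\zeta}{2\zeta}e_0^2+\frac{1-\zeta}4e_3^2\Big)+\frac3{16}e^{-r}I.\tag{10}$$
We show that $\mathcal P>0$.

**Normalization.** Fix a point. Multiply $\Phi$ and its derivatives by the number $\zeta/\sinh r$. Multiply $D$ and $F$ by the number $\sqrt\zeta$, which only rescales $\phi$. Put $E_j=\zeta^{j/2}e_j$, and abbreviate
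$$a=b\zeta,\quad\sigma=1-\tfrac23\zeta,\quad\kappa=1+\tfrac23\zeta,\quad\chi=1-\zeta+\tfrac a2,\quad\ell=\kappa-\tfrac a4,$$
$$L=\tfrac32+\tfrac16\zeta+\tfrac13\zeta^2-\tfrac a4(\kappa+\zeta),\qquad\lambda_0=\tfrac{1+\zeta}2-\tfrac a4+\tfrac{a\zeta}{4\sigma}.$$
Now $D$ differentiates $E_0,\dots,E_3$ to $E_1,\ E_2-\zeta E_0,\ E_3-aE_1,\ -\zeta E_2$. We have $F^2=\frac29\sigma^2$, $F'/F=\kappa/\sigma$ and $F''=F$. Differentiating (10) gives
$$\begin{aligned}\Phi&=\lambda_0E_0^2-E_0E_2+\tfrac1{4\sigma}E_2^2+(1+\tfrac a{4\sigma})E_1^2+\tfrac1{6\sigma}E_3^2,\\\sigma\Phi_s&=LE_0^2-\kappa E_0E_2-\tfrac14E_2^2+\ell E_1^2-\tfrac12E_3^2,\\\Phi_{ss}&=\Phi+\tfrac4\sigma E_0^2+\tfrac4{3\sigma}E_3^2,\\\Phi_\phi&=\chi E_0E_1+E_1E_2-E_0E_3+\tfrac12E_2E_3,\\\Phi_{\phi\phi}&=\chi(E_1^2+E_0E_2-\zeta E_0^2)-aE_1^2+(1-\tfrac\zeta2)E_2^2-\tfrac a2E_1E_3+\tfrac12E_3^2,\\\Phi_{s\phi}-\tfrac{F'}F\Phi_\phi&=2E_0E_1-E_2E_3.\end{aligned}\tag{11}$$

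Let $w_{ij}=E_i(f)E_j(g)-E_j(f)E_i(g)$. Put $W=w_{01}$, $w=w_{12}$ and $J=\zeta W+w$. An independent commuting pair spans a plane with a basis $(u,0),(0,v)$. So (5) and the Plücker relation give
$$w_{03}=w,\qquad w_{23}=-aJ,\qquad w_{02}w_{13}=w^2-aWJ.\tag{12}$$
We will use only these relations. The argument covers all $0\le\zeta\le1$ and $0\le a\le\zeta/6$, including the limit $\zeta=0$.

Choose $\Gamma=\gamma_1w_{01}+\gamma_2w_{12}+\gamma_3w_{03}+\gamma_4w_{23}$, with
$$(\gamma_1,\gamma_2,\gamma_3,\gamma_4)=(0.8+0.5\zeta,\ \ 0.4-0.2\zeta,\ \ 0.4-0.6\zeta,\ \ 0.4).$$

**The first term of (9).** Put $t_j=E_j(\mathbf t)$ and $o_j=E_j(\mathbf o)$. By (8) and (11), $\mathcal H+2\Gamma(\mathbf t,\mathbf o)$ is the sum of a form in $(t_0,t_2,o_1,o_3)$ and a form in $(t_1,t_3,o_0,o_2)$. Their matrices are
$$\begin{pmatrix}A_1&-0.5&1+\gamma_1&\gamma_3\\-0.5&A_2&-\gamma_2&-0.1\\1+\gamma_1&-\gamma_2&A_3&A_5\\\gamma_3&-0.1&A_5&A_4\end{pmatrix},\qquad\begin{pmatrix}B_1&0&1-\gamma_1&\gamma_2\\0&B_2&-\gamma_3&-0.9\\1-\gamma_1&-\gamma_3&B_3&B_5\\\gamma_2&-0.9&B_5&B_4\end{pmatrix},$$
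where
$$(A_1,\dots,A_5)=\big(\lambda_0+\tfrac4\sigma,\ \ \tfrac1{4\sigma},\ \ \chi-a+\tfrac29\kappa\ell,\ \ \tfrac12-\tfrac\kappa9,\ \ -\tfrac a4\big),$$
$$(B_1,\dots,B_5)=\big(1+\tfrac a{4\sigma},\ \ \tfrac3{2\sigma},\ \ \tfrac29\kappa L-\zeta\chi,\ \ 1-\tfrac\zeta2-\tfrac\kappa{18},\ \ \tfrac\chi2-\tfrac{\kappa^2}9\big).$$

Write $[y_0,y_1,y_2]$ for the piecewise affine function with these values at $\zeta=0,\frac12,1$. Tangent lines give
$$1/\sigma\ge[1,\tfrac43,\tfrac83],\qquad\kappa^2\ge[1,\tfrac53,\tfrac{25}9],\qquad\zeta^2\ge[-\tfrac1{16},\tfrac3{16},\tfrac{15}{16}].$$
Expanding, and using $0\le a\le\zeta/6$, gives
$$B_3\ge\tfrac13-\tfrac34\zeta+0.99\zeta^2,\qquad|B_5-(0.39-0.67\zeta)|\le0.03 .$$

Replace $A_5$ by $0$, at the cost of subtracting $a/8$ from $A_3$ and $a/2$ from $A_4$. Replace $B_5$ by $0.39-0.67\zeta$, at the cost of subtracting $0.03$ from $B_3$ and $B_4$. The two matrices are then bounded below by piecewise affine matrices of the same shape, with these values at the nodes:

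| $\zeta$ | $A_1,\dots,A_5$ | $B_1,\dots,B_5$ |
|---|---|---|
| $0$ | $4.5,\ 0.25,\ 1.2,\ 0.38,\ 0$ | $1,\ 1.5,\ 0.24,\ 0.91,\ 0.39$ |
| $1/2$ | $6,\ 0.33,\ 0.8,\ 0.3,\ 0$ | $1,\ 2,\ 0.11,\ 0.64,\ 0.055$ |
| $1$ | $11.6,\ 0.66,\ 0.49,\ 0.23,\ 0$ | $1,\ 4,\ 0.48,\ 0.37,\ -0.28$ |

Eliminate $o_1,o_3$ from the first matrix and $t_1,t_3$ from the second. The Schur complements have the following entries $(11,12,22)$, to within $0.001$:

| $\zeta$ | first matrix | second matrix |
|---|---|---|
| $0$ | $1.379,\ 0.205,\ 0.090$ | $0.093,\ 0.070,\ 0.210$ |
| $1/2$ | $0.714,\ 0.302,\ 0.184$ | $0.102,\ 0.025,\ 0.145$ |
| $1$ | $0.630,\ 0.352,\ 0.535$ | $0.380,\ -0.175,\ 0.127$ |

All six are positive definite. By convexity, $\mathcal H+2\Gamma(\mathbf t,\mathbf o)$ is positive definite in $(\mathbf t,\mathbf o)$ throughout.

**The second term of (9).** From (11) and (12),
$$O=\tfrac{1+3\zeta}2W+w+\tfrac a4(W+J),\qquad\Gamma(f,g)=(0.8+0.5\zeta)W+0.8(1-\zeta)w-0.4aJ,$$
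and
$$\mathcal R=\mathcal R_*+\tfrac{a^2}4(W+J)^2+\tfrac29\Big(\tfrac{L+\kappa^2}4w_{02}^2-\kappa\,w_{02}w_{13}+\tfrac\ell2w_{13}^2\Big),\tag{13}$$
where
$$\begin{aligned}\mathcal R_*={}&\big(\tfrac\chi2W-w-\tfrac a4J\big)^2-\big(1+\tfrac\chi2-\tfrac29\kappa\big)(w^2-aWJ)-\tfrac{a^2}4(W+J)^2\\&-\tfrac29\ell\big(LW^2+\kappa Ww-\tfrac14w^2\big)+\tfrac19\big(Lw^2+a\kappa wJ-\tfrac{a^2}4J^2\big).\end{aligned}$$
The last bracket in (13) is positive definite. Indeed, $L\ge\frac32$ and $\ell\ge0.9\kappa$ give $(L+\kappa^2)\ell\ge0.9\sqrt6\,\kappa^2>2\kappa^2$.

Let $\mathcal C_*$ be $\mathcal C$ with $\mathcal R_*$ in place of $\mathcal R$. We claim that it is positive definite in $(z,W,w)$. For fixed $\zeta$ it is quadratic in $a$, and the coefficient of $a^2$ is
$$-\tfrac{\kappa+\zeta}{72}W^2-\tfrac1{36}J^2\le0.$$
So it suffices to treat $a=0$ and $a=\zeta/6$.

The coefficient of $z^2$ is $3-\sigma^2/\kappa^2>0$. Minimizing over $z$ and multiplying by $3\kappa^2-\sigma^2$ leaves
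$$\mathcal N=(3\kappa^2-\sigma^2)\mathcal R_*+6\kappa\sigma\,O\,\Gamma-\sigma^2(3O^2+\Gamma^2).$$
In both cases $\mathcal N=\sum_{j=0}^6\mathcal N_j\zeta^j$, where the $\mathcal N_j$ are rational symmetric matrices in the variables $(W,w)$. The partial sums $S_j=\mathcal N_0+\dots+\mathcal N_j$ have the following entries, to within $0.01$:

| case | entry | $S_0$ | $S_1$ | $S_2$ | $S_3$ | $S_4$ | $S_5$ | $S_6$ |
|---|---|---|---|---|---|---|---|---|
| $a=0$ | 11 | 0.84 | 4.13 | 3.19 | 6.34 | 1.10 | 1.06 | 1.06 |
| | 12 | 0.24 | 0.18 | 1.34 | −2.77 | −1.04 | −1.04 | −1.04 |
| | 22 | 1.05 | 3.49 | 1.17 | 5.55 | 5.30 | 5.30 | 5.30 |
| $a=\zeta/6$ | 11 | 0.84 | 4.34 | 3.93 | 7.37 | 2.07 | 2.03 | 2.03 |
| | 12 | 0.24 | 0.24 | 1.19 | −2.76 | −0.84 | −0.81 | −0.81 |
| | 22 | 1.05 | 3.26 | 1.08 | 5.67 | 5.47 | 5.47 | 5.47 |

Every $S_j$ is positive definite. Hence so is the convex combination
$$\mathcal N=\sum_{j<6}(\zeta^j-\zeta^{j+1})S_j+\zeta^6S_6.$$
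This proves the claim.

Thus $\mathcal P\ge0$. Equality forces $\mathbf t=\mathbf o=0$, $\Delta=0$ and $f\wedge g=0$, which means that $(X,f)$ and $(Y,g)$ are dependent.

### 6.2. Filling in the disc

At $r_0$, formula (10) gives $F'^2=50/81$. Define $\psi_0>0$ by $b\cosh^2\psi_0=50/81$. Choose a smooth function $j$ on $[0,\psi_0]$, equal to $\tanh\psi$ near $0$, with
$$d\sinh\psi\le(p+q)\,j(\psi)\le d\sinh\psi+d.\tag{14}$$
This is possible because $p+q>d$. It implies $j<1$.

Define $F$, $s$ and $A$ by
$$\partial_\psi\log F=\frac{\tanh\psi}{j^2},\qquad F'=d\cosh\psi,\qquad A'=d\sinh\psi,$$
starting with $s=\psi$, $F=d\sinh s$ and $A=d(\cosh s-1)$ near $0$. Then $FF''=j^2F'^2$. For a constant $\rho>0$, put
$$\Phi=2F\,u\cdot v+A\big(\rho|u|^2+\rho^{-1}|v|^2\big).\tag{15}$$
Near the origin, $\Sigma$ is the hyperbolic plane and $\Phi$ is affine in the hyperboloid coordinates. So both are smooth.

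Differentiation gives $\nabla^2\Phi=\mathsf B\otimes\mathsf N$, where
$$\mathsf B=\psi'ds^2+FA'd\phi^2,\qquad\mathsf N=2A'u\cdot v+F'\big(\rho|u|^2+\rho^{-1}|v|^2\big).$$
Both forms are positive definite, also at the origin.

We check that $\mathcal P>0$. If $f,g$ are dependent, we may take $f=0$. Then, for $s>0$,
$$\mathcal P=(3-j^2)F'^2\Delta^2+\tfrac12\mathsf B(X,X)\mathsf N(g,g)>0 .$$

Otherwise take $f=(u,0)$ and $g=(0,v)$, with $\rho|u|^2=\rho^{-1}|v|^2=1$. Let $\vartheta\in[0,\pi]$ be the angle between $u$ and $v$. Put $m=A'\sin\vartheta$ and $y=F'|\Delta|$. Then
$$|O|=(p+q)F\sin\vartheta,\qquad-\textstyle\sum_i\det\partial_i\Phi=b-m^2,\qquad\det\mathsf N=b+m^2.$$
By the arithmetic–geometric mean inequality,
$$\mathcal H=\psi'\mathsf N(\mathbf t,\mathbf t)+FA'\mathsf N(\mathbf o,\mathbf o)\ge2jy\sqrt{b+m^2}.$$
Hence
$$\mathcal P\ge\frac b2-\Big(jy-\frac12\sqrt{b+m^2}\Big)^2+3\Big(y-\frac{p+q}2\sin\vartheta\Big)^2.$$
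By (14), both $(p+q)j\sin\vartheta$ and $\sqrt{b+m^2}$ lie in $[m,m+d]$. Minimizing over $y$ therefore gives
$$\mathcal P\ge\frac b2-\frac{3b}{4(3-j^2)}\ge\frac b8.$$

At the origin $O=0$, so only $\mathrm{vol}=0$ needs attention. There $\mathcal P=\frac12\mathcal H>0$ in the dependent case, and $\mathcal P\ge b/4$ in the other.

**Joining (15) to (10).** At $r_0$, formula (10) gives
$$\frac\Phi{\sinh r_0}=\Psi+\tfrac34I,\qquad\frac F{F'}\,\frac{\Phi_s}{\sinh r_0}=\Psi-\tfrac3{20}I+\tfrac15e_0^2+\tfrac1{10}e_3^2.$$
Write $\Psi-\frac3{20}I=(1+\frac b4)(2u\cdot v+c_1|u|^2+c_2|v|^2)$. The formulas for $\Psi$ and $I$ give $c_1,c_2>0$ and
$$c_1c_2\ge1-\tfrac85b>1-\tfrac{81}{50}b=\tanh^2\psi_0.$$
Choose $\rho$ with $\rho\tanh\psi_0\le c_1$ and $\rho^{-1}\tanh\psi_0\le c_2$.

Rescale the disc so that $F$ matches (10) at its boundary $s_0$. Then $F'$ matches too. Multiply (15) by a positive constant and add a constant combination of $|u|^2$ and $|v|^2$, so that $\Phi$ matches. By the choice of $\rho$,
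$$\frac F{F'}\Phi_s(s_0^-)\le\sinh r_0\,\big(\Psi-\tfrac3{20}I\big)\le\frac F{F'}\Phi_s(s_0^+).$$
So the jump of $\Phi_s$ is positive semidefinite. Also, $A\le F\tanh\psi_0$ gives $\Phi(s_0)-\Phi(0)\le\frac F{F'}\Phi_s(s_0^-)$. Hence
$$\Phi(0)\ge\tfrac9{10}\sinh r_0\,I>0.$$

Now mollify $F$ and $\Phi$ near $s_0$. The quantities $F,F',\Phi$ change by $o(1)$. Up to $o(1)$, the triple $(F'',\Phi_s,\Phi_{ss})$ becomes a convex combination of its two one-sided values, except that $\Phi_{ss}$ gains a nonnegative multiple of the jump.

That extra term does not decrease $\mathcal P$. Moreover, $\mathcal P$ is affine in $F''$ and $\Phi_{ss}$. It is concave in $\Phi_s$ along a semidefinite direction, because $-\det$ is. By compactness of the set of planes, a sufficiently fine mollification has $\mathcal P>0$. We cut it off away from $s_0$, where it converges in $C^2$. This gives an admissible pair on $[0,\infty)$.

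### 6.3. Adjustment at infinity

Put $y=2/(9F^2)$, and consider pairs of the form
$$\Phi=\varrho\,\big(\lambda e_0^2+y(e_1^2-\nu e_0e_2)+m_2y^2e_2^2+m_3y^3e_3^2\big).\tag{16}$$
By (11), the pair (10) has this form. As $s\to\infty$, its coefficients $(\lambda,\nu,m_2,m_3)$ tend to $(\frac12,1,\frac14,\frac16)$. Their first two derivatives tend to zero, as do those of $\log F-s$ and $\log\varrho-3s$.

The target (7) has coefficients $(\frac23,0,\frac98,\frac{27}{16})$. Join these two quadruples by an affine segment with parameter $\vartheta\in[0,1]$.

Normalize as in §6.1, with $y$ in place of $\zeta$. In the limit where $y$ and the derivatives just listed vanish, $D$ differentiates $E_0,\dots,E_3$ to $E_1,E_2,E_3,0$. The relations (12) hold with $a=0$. We have $F=F'=F''$, $F^2=\frac29$, and
$$\partial_s^i\Phi=3^i\lambda E_0^2+E_1^2-\nu E_0E_2+(-1)^im_2E_2^2+(-3)^im_3E_3^2\qquad(i=0,1,2).$$
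We show that $\mathcal P>0$ for these limit data along the whole segment.

Let $(\gamma_1,\dots,\gamma_4)$ run affinely from $(0.8,0.4,0.4,0.4)$ to $(\frac23,1,0,\frac98)$. Then $\mathcal H+2\Gamma(\mathbf t,\mathbf o)$ is affine in $\vartheta$. At $\vartheta=0$ it is positive definite by §6.1. At $\vartheta=1$ it equals
$$\tfrac23(3t_0+o_1)^2+(t_1+\tfrac23o_0+o_2)^2+\tfrac98(\tfrac89o_1-t_2+o_3)^2+\tfrac34(o_2-\tfrac92t_3)^2.\tag{17}$$

For the second term of (9), we have $O=\lambda W+w$, $w_{02}w_{13}=w^2$, and
$$\begin{aligned}\mathcal R={}&(\lambda W-w)^2-\big(4\lambda m_2+\nu(2-\nu)\big)w^2+\tfrac29\big((m_2+9\lambda m_3)w^2-3\lambda W^2-\nu Ww\big)\\&+\tfrac29\big((3\lambda m_2+\tfrac14\nu^2)w_{02}^2+3m_3w_{13}^2\big).\end{aligned}$$
The product of the two coefficients in the last bracket is at least
$$(\tfrac58+\tfrac{15}{16}\vartheta)(\tfrac12+\tfrac{73}{16}\vartheta)>(\tfrac12+2\vartheta)^2.$$
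So that bracket is $(1+4\vartheta)w^2$ plus a positive definite form in $w_{02},w_{13}$. Drop the latter form and minimize $\mathcal C$ over $z$. The resulting matrix in $(W,w)$ has the following entries $(11,12,22)$, with coefficients to within $0.001$:
$$0.422+0.112\vartheta-0.089\vartheta^2,\qquad0.119-0.182\vartheta+0.063\vartheta^2,\qquad0.524+1.183\vartheta+0.904\vartheta^2.$$
On $[0,1]$ the diagonal entries exceed $0.4$, and the off-diagonal entry has absolute value below $0.13$. Hence $\mathcal C\ge0$, with equality only if $\Delta=0$ and $f\wedge g=0$. This proves $\mathcal P>0$ for $\vartheta<1$.

Suppose $\mathcal P=0$ on a plane at $\vartheta=1$. We may take $f=0$, and then $X\ne0$ and $g\neq0$. The four squares in (17) vanish at $\mathbf t=\tau_1g$, $\mathbf o=\omega_1g$. This is a linear system for $g$ with determinant $\frac{27}2(\tau_1^2+\frac29\omega_1^2)^2\ne0$, a contradiction.

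By compactness, there is $\delta>0$ such that (16) has $\mathcal P>0$ wherever:

- $F>1/\delta$;
- $(\lambda,\nu,m_2,m_3)$ is within $\delta$ of the segment;
- the first two derivatives of these four coefficients, of $\log F-s$ and of $\log\varrho-3s$ have absolute value less than $\delta$.

Far out, cut off the decaying terms of (10), and then move the coefficients slowly along the segment. For small $\varphi$, we may then change $(\log F)'$ slowly from $1$ to $\cos\varphi$, and $(\log\varrho)'$ from $3$ to $\gamma$. After multiplying $\Phi$ by a constant we obtain (7). This proves Proposition 6. ∎

## 7. Proof of the Theorem

Fix $\varphi$ and $(F,\Phi)$ as in Proposition 6, and then $F_0$ as in Proposition 4. Choose $s_1>2$ so that (7) holds and $F\ge F_0$ for $s\ge s_1-1$.

On $[s_1-1,s_1]$, put
$$\mu=\frac{e^{2\gamma s}}{108F^6}=\mathrm{const}\cdot e^{2\sqrt3\,s\sin\varphi}.$$
Extend $\mu$ to a smooth positive even function on $[-s_1,s_1]$ with $\mu''>0$. For example, on $[0,s_1]$ take a regularized maximum of this exponential and a suitable nearly constant function $c+c's^2$.

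Now let $\Lambda$ be large. On the straight part of the curve in §4,
$$\partial_t\alpha_2=-\cos\varphi,\qquad2\partial_t\alpha_1=\gamma.$$
Introduce $s=\mathrm{const}-t$ so that $e^{\alpha_2}=F(s)$ on $[s_1-1,s_1]$. On this interval $3e^{-2\alpha_1}=\varepsilon e^{\gamma s}$, for a constant $\varepsilon$ that tends to $0$ as $\Lambda\to\infty$. Formula (3) becomes
$$h^-=F^{-2}V^2+\varepsilon e^{\gamma s}\Big(\frac{e_0^2}{(1-\varepsilon e^{\gamma s}/3)^2}+\frac{e_1^2}{3F^2}+\frac{e_2^2}{12F^4}+\frac{e_3^2}{36F^6}\Big)+\varepsilon^2\mu Z^2.$$
This is (4), with $\Phi$ changed by $O(\varepsilon)$ in $C^2$.

Interpolate between $h^+$ and $h^-$ with a fixed cutoff on $[s_1-1,s_1]$. The result is a smooth invariant tensor on $P_k$ or $Q_k$. For large $\Lambda$, it is good on $s\le s_1$ by Proposition 5, and on the rest of the manifold by Proposition 4. Lemma 3 gives an invariant metric of positive sectional curvature.

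This covers all $n\ge2$. The remaining manifolds $P_1$, $Q_1$ and $P_2$ are the known cases. ∎
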